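# Kernels and $L^2$-Determinants of Elliptic Operators

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Twisted operators
2. A Mahler inequality
3. A determinant estimate
4. Integrality and determinant class
5. Convergence in towers

## Introduction

M. Atiyah [At] showed that an elliptic operator $D_\Gamma$ on a closed manifold has the same index as its lift $D$ to a $\Gamma$-covering, if dimensions upstairs are taken in the sense of von Neumann. This determines neither the number $h^{(2)}(D_\Gamma)=\dim_\Gamma\ker D$ nor the spectrum of $D$ near zero. For the Laplacian on forms much more is known. There $h^{(2)}$ is the limit of the normalized Betti numbers in every normal tower [Lü1], the $L^2$-determinant exists for sofic $\Gamma$ [ES], and $h^{(2)}$ is an integer for many groups, among them the right-angled Artin groups [LOS]. All of this rests on de Rham's theorem, which replaces the operator by a finite matrix over the group ring.

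A general elliptic operator has no such model. In his study of generalized Laplacians, A. Deitmar [De] had to assume a positive Gromov–Novikov–Shubin invariant in order to define the $L^2$-determinant. He obtained convergence of the normalized kernel dimensions from a uniform spectral gap or a uniform heat decay, and asked whether it holds for every generalized Laplacian. The unconditional results I know in the literature concern operators derived from flat bundles [J1, BJ], invariant operators on symmetric spaces [DW], and virtually abelian groups, where Floquet theory applies [Ku].

We treat **all** elliptic operators when $\Gamma$ is **virtually special**, by which we mean that a subgroup of finite index embeds in a right-angled Artin group. This class contains free groups, surface groups and Coxeter groups [HW1, HW2]. It also contains the groups of all closed hyperbolic 3-manifolds, all cubulated hyperbolic groups [Ag2], and the cocompact arithmetic hyperbolic lattices of simplest type [BHW]. For such $\Gamma$ we prove:

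**a)** For every normal tower $(\Gamma_j)$,
$$\frac{\dim\ker D_{\Gamma_j}}{[\Gamma:\Gamma_j]}\longrightarrow h^{(2)}(D_\Gamma).$$

**b)** The operator $D^*D$ is of determinant class. So the $L^2$-determinant of every semipositive generalized Laplacian exists and is nonzero.

**c)** If $\Gamma$ itself lies in a right-angled Artin group, then $h^{(2)}(D_\Gamma)$ is an integer, and
$$h^{(2)}(D_\Gamma)=\min_\rho\frac{\dim\ker D_\rho}{\dim\rho}.$$
Here $D_\rho$ runs over the twists of $D_\Gamma$ by finite dimensional unitary representations.

Statement a) answers Deitmar's question for these groups, and b) removes his standing hypothesis. As consequences, eta invariants of all Dirac operators converge in towers, and the point spectrum of a selfadjoint $D$ is discrete. Statement c) extends the flat band criterion of Floquet theory to nonabelian groups. Its closest relatives are discrete: the universality theorem of Jaikin-Zapirain for matrices over group rings [J2], and the fact that eigenvalues on a covering tree descend to the base graph [BGM, ACSY].

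For $\Gamma=\mathbb Z^d$ the key fact is that a nonzero analytic function on the torus of characters has an integrable logarithm. We replace this torus by a sequence of tori of representations, of growing dimension. Each passes through a trivial representation, while a random point on it is close to the regular representation. We therefore need an estimate for the logarithm whose constants do not depend on the number of variables.

Section 1 sets up the twisted operators. The estimate is proved in Section 2, and in Section 3 it is applied to a Fredholm determinant. Section 4 contains the proofs of b) and c). Section 5 proves a) and draws the consequences for regularized determinants and eta invariants.

## 1 Twisted operators

**1.1** Let $X_\Gamma$ be a closed connected Riemannian manifold of dimension $n$, and let $X\to X_\Gamma$ be a normal covering with group $\Gamma$. The main case is the universal covering. Let $D_\Gamma$ be an elliptic differential operator of positive order, with smooth coefficients, on sections of a Hermitian bundle $E$. It may take values in another bundle. Let $D$ be its lift to $X$, acting on $L^2$-sections.

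A finite dimensional representation $\rho:\Gamma\to GL(V)$ defines the **twisted operator** $D_\rho$, namely $D\otimes1$ acting on equivariant sections of $E\otimes V$. For $\rho=\mathbb C[\Gamma/\Gamma']$ this is the lift $D_{\Gamma'}$ to $\Gamma'\backslash X$.

If $D_\Gamma$ is selfadjoint and $\rho$ is unitary, we put
$$\mu(I)=\operatorname{tr}_\Gamma 1_I(D),\qquad \mu_\rho(I)=\frac{\operatorname{tr}1_I(D_\rho)}{\dim\rho}.$$
A semipositive $D$ is **of determinant class** if $\int_0^1\mu((0,x])\,\frac{dx}{x}<\infty$. In questions about kernels we may replace $D$ by $D^*D$, and so assume it semipositive. It then has even order $2m$ and a positive definite symbol.

**1.2** We need perturbations of finite rank. Let $f_1,\dots,f_k$ be smooth sections of $E$, each supported in a small closed ball, any two of these balls being equal or disjoint. The case $k=0$ is allowed. Put
$$\Pi_\Gamma=\sum_a\langle\,\cdot\,,f_a\rangle f_a.$$
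Flat bundles are trivial over balls, so each summand can be twisted by $\rho$ and lifted to $X$. The lift $\Pi$ is bounded and semipositive, and $\dim_\Gamma(\ker\Pi)^\perp\le k$. For selfadjoint $D$ we write $L=D+\Pi$, and use $L_\Gamma$, $L_\rho$, $\mu^L$, $\mu^L_\rho$ as above.

A **random representation** is a measurable family of unitary representations of one finite dimension, indexed by a probability space. A sequence $(\rho_j)$ of these is **asymptotically regular** if
$$\mathbb E\,\frac{\operatorname{tr}\rho_j(\gamma)}{\dim\rho_j}\to0\qquad\text{for all }\gamma\ne1.$$
A normal tower is a decreasing sequence of normal subgroups $\Gamma_j$ of finite index with trivial intersection. Its representations $\mathbb C[\Gamma/\Gamma_j]$ are asymptotically regular.

**Lemma 1.3** *If $(\rho_j)$ is asymptotically regular, then $\mathbb E\int f\,d\mu^L_{\rho_j}\to\int f\,d\mu^L$ for every rapidly decreasing continuous function $f$. In particular, Kazhdan's inequality holds:*
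$$\limsup_j\mathbb E\,\mu^L_{\rho_j}(\{0\})\le\mu^L(\{0\}).$$

**Proof:** Choose real smooth functions $\chi_a$, supported in small balls, with $\sum\chi_a^2=1$. For $s>0$ let $R=(D_\Gamma+is)^{-1}$, and put
$$T_\rho=\sum_a(\chi_aR\chi_a)_\rho,\qquad S_\rho=\sum_a([D_\Gamma,\chi_a]R\chi_a)_\rho+\Pi_\rho T_\rho.$$
Then $(L_\rho+is)T_\rho=1+S_\rho$.

Restrict equivariant sections to a bounded fundamental domain. The two operators become finite sums $\sum T_\gamma\otimes\rho(\gamma)$ and $\sum S_\gamma\otimes\rho(\gamma)$, with coefficients independent of $\rho$. The $T_\gamma$ lie in the Schatten class of exponent $l=n+1$, and $\sum\|S_\gamma\|\to0$ as $s\to\infty$. For large $s$ the Neumann series gives
$$(L_\rho+is)^{-1}=\sum_\gamma R_\gamma\otimes\rho(\gamma),\qquad\sum_\gamma\|R_\gamma\|_l<\infty.$$
With the regular representation in place of $\rho$, the same formula gives the resolvent of $L$. So for $a+b\ge l$ there is a summable family $(c_\gamma)$ with
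$$\int(x+is)^{-a}(x-is)^{-b}\,d\mu^L_\rho=\sum_\gamma c_\gamma\frac{\operatorname{tr}\rho(\gamma)}{\dim\rho},$$
and $c_1$ is the same integral against $\mu^L$. Dominated convergence and the Stone–Weierstrass theorem show that the finite measures $(x^2+s^2)^{-l}\,\mathbb E\mu^L_{\rho_j}$ converge weakly on $\mathbb R\cup\{\infty\}$ to $(x^2+s^2)^{-l}\mu^L$. $\square$

**1.4** A **right-angled Artin group** $A$ is given by a graph on $\{1,\dots,r\}$. It has generators $t_1,\dots,t_r$ and relations $t_it_j=t_jt_i$ for adjacent $i,j$. Call a tuple $Z=(Z_1,\dots,Z_r)$ of square matrices **compatible** if $Z_iZ_j=Z_jZ_i$ for adjacent $i,j$. Then $\rho_Z(t_i)=\exp Z_i$ defines a representation of $A$.

**Lemma 1.5** *Let $\Gamma\subset A$ and let $D_\Gamma$ have order $2m$. There are differential operators $B_\alpha$ of order at most $2m-|\alpha|$ such that, for all compatible $Z$, the operator $L_{\rho_Z}$ is conjugate by a smooth bundle isomorphism to*
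$$L_Z=L_\Gamma\otimes1+\sum_\alpha B_\alpha\otimes Z^\alpha.$$
*The sum runs over the multi-indices with $1\le|\alpha|\le2m$ that are supported on pairwise adjacent indices.*

**Proof:** Let $\mathcal S\subset(\mathbb R/\mathbb Z)^r$ consist of the points whose nonzero coordinates have pairwise adjacent indices. This is the Salvetti complex, a $K(A,1)$ [Ch]. Choose a map $\phi:X_\Gamma\to\mathcal S$ that induces $\pi_1X_\Gamma\to\Gamma\subset A$ and sends the balls of 1.2 to $0$. Choose a smooth map $\psi:X_\Gamma\to(\mathbb R/\mathbb Z)^r$ at distance less than $1/8$ from $\phi$ in each coordinate.

Let $\beta$ be a 1-form on the circle, supported in $[1/4,3/4]$, with integral $\pm1$. On the $1/8$-neighbourhood of $\mathcal S$, the forms $\beta(y_i)$ and $\beta(y_j)$ have disjoint supports if $i\neq j$ are not adjacent. Hence the connection $d+\sum Z_i\beta(y_i)$ is flat there. For the appropriate sign of $\beta$ its holonomy is $\rho_Z$.

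Pull this connection back by $\psi$. The closed forms $\omega_i=\psi_i^*\beta$ vanish on the balls of 1.2, so the twist of $\Pi_\Gamma$ is $\Pi_\Gamma\otimes1$. Near any point, the twist of $D_\Gamma$ is $e^{-\Phi}(D_\Gamma\otimes1)e^\Phi$. Here $\Phi=\sum Z_i\varphi_i$ with $d\varphi_i=\omega_i$, and only pairwise commuting $Z_i$ occur. Expand this expression in iterated commutators of $D_\Gamma$ with the $\varphi_i$. Each commutator lowers the order by one and depends only on the forms $\omega_i$. $\square$

## 2 A Mahler inequality

**2.1** Let $\mathbb T$ be the unit circle with its probability measure. For a polynomial $P$ in $d$ variables, of degree at most $k$ in each, Mahler [Ma] showed that
$$\int_{\mathbb T^d}\log|P|\ge\log|P(1,\dots,1)|-kd\log2.$$
We need a version without degrees. Dimension-free estimates of a different kind, for bounded analytic functions on balls, are in [NSV].

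**Theorem 2.2** *For every $q>1$ there is a constant $C_q$ with the following property. If $U$ is plurisubharmonic on $(\mathbb C^*)^d$ and*
$$U(z)\le\sum_{w=1}^d\big|\log|z_w|\big|^q,\tag{1}$$
*then*
$$\int_{\mathbb T^d}U\ \ge\ 2^{q-1}U(1,\dots,1)-C_q\,d.$$

**Remark:** One cannot allow the bound $\sum|z_w|$ in (1). The function $d\log|(z_1+\dots+z_d)/d|$ satisfies that bound and vanishes at $(1,\dots,1)$, but its mean is asymptotic to $-\frac12d\log d$.

The proof integrates out one variable at a time, always choosing a variable that costs little. Fix $d$, and put $b=(4^q+1)d$ and $\mathcal A=\{|\log|z||\le4\}$. For a plurisubharmonic function $U$ of $k\le d$ variables satisfying (1), set
$$\delta(U)=b-\max_{\mathcal A^k}U\ \ge\ d.$$
Fixing one variable $z_w$ on $\mathbb T$ gives a function $U_{z_w}$ of $k-1$ variables, which again satisfies (1).

**Lemma 2.3** *Suppose $k\ge1$ and $\delta=\delta(U)<\infty$. Put $c=16(5^q+1)$. Then for some index $w$,*
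$$\int_{\mathbb T}\delta(U_{z_w})\,dz_w\le\delta+c\,(\delta/k)^{1-1/q}.$$

**Proof:** Let $M(x)$ be the maximum of $U$ on the torus $\log|z_v|=x_v$, $v=1,\dots,k$. This is a finite convex function on $\mathbb R^k$. Let $x^*$ be a point of $[-4,4]^k$ where $M$ attains its maximum $M^*=b-\delta$ on that cube. Let $a$ be a subgradient of $M$ at $x^*$, and choose $w$ with $|a_w|$ minimal.

Put $t=(\delta/k)^{1/q}\ge1$, and move each coordinate $x_v^*$ by $t\operatorname{sgn}a_v$. The subgradient inequality and (1) give
$$M^*+kt|a_w|\le k(4+t)^q\le5^q\delta.$$
Since $M^*\ge-\delta$, it follows that
$$|a_w|\le(5^q+1)(\delta/k)^{1-1/q}.\tag{2}$$

Now replace only $x_w^*$ by $0$. The subgradient inequality yields a point $z^0\in\mathcal A^k$ with $|z_w^0|=1$ and $U(z^0)\ge M^*-4|a_w|$. Consider
$$v(\zeta)=M^*-U(z_1^0,\dots,z_w^0e^\zeta,\dots,z_k^0).$$
This function is superharmonic, $2\pi i$-periodic and nonnegative for $|\operatorname{Re}\zeta|\le4$, and $v(0)\le4|a_w|$. Its mean $\bar v(x)$ over a period of the line $\operatorname{Re}\zeta=x$ is concave, and nonnegative on $[-4,4]$. Therefore $\bar v(x)\ge\bar v(0)/2$ for $|x|\le2$.

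The disc $|\zeta|\le4$ contains the rectangle $[-2,2]\times[-\pi,\pi]$. The mean value inequality gives $16\pi\,v(0)\ge4\pi\,\bar v(0)$, so $\bar v(0)\le16|a_w|$. Finally, $\delta(U_{z_w})\le\delta+v(\zeta)$ when $z_w=z_w^0e^\zeta\in\mathbb T$. Together with (2) this proves the lemma. $\square$

**Proof of the theorem:** Put $c_k=\frac cq\sum_{j=1}^kj^{1/q-1}$, so that $c_k\le ck^{1/q}$. We show by induction on $k$ that
$$b-\int_{\mathbb T^k}U\le\big(\delta(U)^{1/q}+c_k\big)^q.\tag{3}$$
For $k=0$ this is an equality. For the inductive step we may assume $\delta=\delta(U)<\infty$. Choose $w$ by the lemma and apply (3) to the functions $U_{z_w}$. The function $y\mapsto(y^{1/q}+c_{k-1})^q$ is increasing and concave, so Jensen's inequality gives
$$b-\int_{\mathbb T^k}U\le\Big(\big(\delta+c(\delta/k)^{1-1/q}\big)^{1/q}+c_{k-1}\Big)^q.$$
By concavity of $y^{1/q}$, the first summand in the bracket is at most $\delta^{1/q}+\frac cqk^{1/q-1}$. This proves (3).

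For $k=d$ we have $\delta(U)\le b-U(1,\dots,1)$. Hence
$$b-\int_{\mathbb T^d} U\le2^{q-1}\big(b-U(1,\dots,1)+c^qd\big),$$
and the theorem follows. $\square$

## 3 A determinant estimate

**3.1** In this section $\Gamma$ lies in a right-angled Artin group $A$, and $D_\Gamma$ is semipositive of order $2m$. Put $q=2m+n$ and
$$g(x)=-\log(1-e^{-x}),\qquad g(0)=\infty.$$

**Theorem 3.2** *If $L_\Gamma=D_\Gamma+\Pi_\Gamma$ is invertible, then*
$$\int g\,d\mu^L\le2^{q-1}\operatorname{tr}g(L_\Gamma)+C<\infty.$$
*In particular, $L$ is injective and of determinant class. The constant $C$ stays bounded when $D_\Gamma$ varies in a compact family.*

We first record the consequence that will be used in the later sections.

**Corollary 3.3** *For every finite dimensional unitary representation $\rho$ of $\Gamma$,*
$$h^{(2)}(D_\Gamma)\le\frac{\dim\ker D_\rho}{\dim\rho}.$$
*If equality holds for some $\rho$, then $D$ is of determinant class.*

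**Proof of the corollary:** Regard $D_\rho$ as an elliptic operator on $X_\Gamma$. Its lift is $D\otimes1$, whose spectral measure is $\dim\rho\cdot\mu$.

Let $k=\dim\ker D_\rho$. Choose $k$ point evaluations of components of sections that are independent on $\ker D_\rho$, and smooth them out. This gives sections $f_1,\dots,f_k$ as in 1.2 for which $D_\rho+\Pi_\Gamma$ is invertible. Let $L$ be the lift of this operator.

Intersect the spectral subspace of $D\otimes1$ for $[0,x]$ with $\ker\Pi$. This lowers the $\Gamma$-dimension by at most $k$, and on the intersection $\langle Lu,u\rangle\le x\|u\|^2$. Hence
$$\dim\rho\cdot\mu([0,x])\le k+\mu^L([0,x]).$$
The theorem says that $\mu^L(\{0\})=0$, which gives the inequality. In the case of equality we obtain $\dim\rho\cdot\mu((0,x])\le\mu^L((0,x])$, and $L$ is of determinant class. $\square$

**3.4** For compatible $Z$ consider the Fredholm determinant
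$$P(Z)=\det\big(1-e^{-L_Z}\big).$$
The operator $L_Z$ is elliptic with a positive definite symbol independent of $Z$. So $e^{-L_Z}$ is a contour integral of any high power of the resolvent. It is therefore of trace class, and holomorphic in trace norm along holomorphic families of $Z$.

We have $P(Z)=\prod(1-e^{-\lambda_\nu})$, where $\lambda_\nu$ runs over the eigenvalues of $L_Z$ with algebraic multiplicity. By Lemma 1.5, $P(Z)$ depends only on $\rho_Z$. If $\rho_Z$ is unitary, then
$$-\log P(Z)=\dim\rho_Z\int g\,d\mu^L_{\rho_Z}.\tag{4}$$

**Lemma 3.5** *There is a constant $C$, independent of the size of the matrices, such that every compatible tuple of normal matrices satisfies*
$$\log|P(Z)|\le C\operatorname{tr}\Big(1+\sum_i|Z_i|^q\Big).$$

**Proof:** Let $\Lambda=(1+\nabla^*\nabla)^{1/2}$ on $E$. Gårding's inequality gives $L_\Gamma\ge2c\Lambda^{2m}-C$ for some $c>0$.

The matrices occurring in a monomial $Z^\alpha$ are normal and commute. Since $B_\alpha$ has order at most $2m-|\alpha|$, the polar decomposition of $Z^\alpha$ gives
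$$|\langle(B_\alpha\otimes Z^\alpha)u,u\rangle|\le C\big\langle(\Lambda^{2m-|\alpha|}\otimes|Z^\alpha|)u,u\big\rangle.$$
By Young's inequality for commuting positive operators, the operator on the right is at most $\varepsilon\Lambda^{2m}\otimes1+C_\varepsilon\sum_i1\otimes|Z_i|^{2m}$. Summing over $\alpha$, we obtain $\operatorname{Re}\langle L_Zu,u\rangle\ge\langle Hu,u\rangle$, where
$$H=c\Lambda^{2m}\otimes1-1\otimes Y,\qquad Y=C\Big(1+\sum_i|Z_i|^{2m}\Big)\ge1.$$

Choose an orthonormal sequence $u_\nu$ that triangularizes $L_Z$ on the span of its generalized eigenvectors. Then $\lambda_\nu=\langle L_Zu_\nu,u_\nu\rangle$. The function $f(x)=\log(1+e^{-x})$ is positive, decreasing and convex, so
$$\log|P(Z)|\le\sum_\nu f(\operatorname{Re}\lambda_\nu)\le\sum_\nu f(\langle Hu_\nu,u_\nu\rangle)\le\operatorname{tr}f(H).$$
Put $p=1+n/(2m)$. By Weyl's law, $\operatorname{tr}f(c\Lambda^{2m}-y)\le Cy^p$ for $y\ge1$. Diagonalizing $Y$ gives $\operatorname{tr}f(H)\le C\operatorname{tr}Y^p$. The triangle inequality for the Schatten $p$-norm completes the proof, since $2mp=q$. $\square$

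**3.6** We now construct the tori. For $N\ge2$ let $A^{(N)}$ be the quotient of $A$ by the relations $t_i^N=1$. Call an index sequence $i_1,\dots,i_l$ **reduced** if any two equal entries are separated by an entry that is neither equal nor adjacent to them.

We use two facts on graph products [Gr]:

- In $A$ and in $A^{(N)}$, the nontrivial elements are exactly the products $t_{i_1}^{a_1}\cdots t_{i_l}^{a_l}$ with $l\ge1$, nontrivial factors, and a reduced index sequence.
- The group $A^{(N)}$ is residually finite.

Choose a finite quotient $Q$ of $A^{(N)}$ in which none of these products with $l\le N$ becomes trivial. On $\ell^2(Q)$ the generator $t_i$ has $N$ eigenprojections $p_{i1},\dots,p_{iN}$, each of rank $|Q|/N$. They are polynomials in $t_i$. So for every $z\in(\mathbb C^*)^{rN}$ the formula
$$\rho_{N,z}(t_i)=\sum_{k=1}^Nz_{ik}\,p_{ik}$$
defines a representation of $A$. It is trivial for $z=(1,\dots,1)$ and unitary for $z\in\mathbb T^{rN}$.

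**Lemma 3.7** *For $z$ uniformly distributed on $\mathbb T^{rN}$, the sequence $(\rho_{N,z})_N$ is asymptotically regular.*

**Proof:** Write $\gamma\neq1$ as a product $t_{i_1}^{a_1}\cdots t_{i_l}^{a_l}$ as above, and let $N\ge l$. We have $\rho_{N,z}(t_{i_s}^{a_s})=c_s+b_s$, where
$$c_s=\frac1N\sum_kz_{i_sk}^{a_s}$$
and $b_s$ is a linear combination of nontrivial powers of $t_{i_s}$ in $Q$. Here $\mathbb E|c_s|^2=1/N$ and $\|b_s\|\le2$.

By the choice of $Q$, the product $b_1\cdots b_l$ has trace zero. It differs from $\rho_{N,z}(\gamma)$ by at most $2^l\sum|c_s|$ in norm. Thus the expected normalized trace of $\rho_{N,z}(\gamma)$ is $O(N^{-1/2})$. $\square$

**Proof of Theorem 3.2:** For $\zeta\in\mathbb C^{rN}$ put $Z_i=\sum_k\zeta_{ik}p_{ik}$. This is a compatible tuple of normal matrices, and $\rho_Z=\rho_{N,z}$ with $z=e^\zeta$. Since $P$ depends only on $\rho_Z$, it defines a holomorphic function $P(z)$ on $(\mathbb C^*)^{rN}$.

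Apply Lemma 3.5 with $|\operatorname{Im}\zeta_{ik}|\le\pi$. This gives
$$\frac1{|Q|}\log|P(z)|\le\frac{C_1}N\sum_{i,k}\Big(1+\big|\log|z_{ik}|\big|^q\Big),$$
with $C_1$ independent of $N$. So Theorem 2.2, with $d=rN$, applies to
$$U=\frac N{C_1|Q|}\log|P|-rN.$$
At $z=(1,\dots,1)$ we have $\log P=-|Q|\operatorname{tr}g(L_\Gamma)$. In view of (4), the conclusion of Theorem 2.2 implies
$$\mathbb E\int g\,d\mu^L_{\rho_{N,z}}\le2^{q-1}\operatorname{tr}g(L_\Gamma)+C_1r\,(2^{q-1}+C_q).$$
The right side is independent of $N$. By Lemmas 1.3 and 3.7 it also bounds $\int f\,d\mu^L$ for each compactly supported continuous $f$ with $0\le f\le g$. Let $f$ increase to $g$.

The constant $C_1$ depends on the operator only through Gårding's inequality and the norms of the $B_\alpha$. This gives the last assertion. $\square$

## 4 Integrality and determinant class

**Theorem 4.1** *Let $\Gamma$ lie in a right-angled Artin group $A$, and let $D_\Gamma$ be any elliptic operator. Then $h^{(2)}(D_\Gamma)$ is an integer, and*
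$$h^{(2)}(D_\Gamma)=\min_\rho\frac{\dim\ker D_\rho}{\dim\rho},$$
*the minimum being taken over the finite dimensional unitary representations of $\Gamma$.*

We will round ranks by means of division algebras. This device occurs in [IQS], and the combination of division rings with the chains below occurs in [Ki].

**4.2** The group $A$ has a chain $A=A_0\supset A_1\supset\cdots$ of normal subgroups of finite index, with trivial intersection, such that
$$K_j:=\ker\big(A_j\to H_1(A_j,\mathbb Q)\big)\subset A_{j+1}.$$
Indeed, Agol [Ag1] proves this property for a subgroup of finite index. It passes to subgroups, and $t_i\mapsto t_i^k$ embeds $A$ in any given subgroup of finite index for suitable $k$.

Fix $j$ and put $G=A/K_j$. The normal subgroup $G_0=A_j/K_j$ is free abelian, of finite index $e$. The group $G$ is poly-$\mathbb Z$, because $A/K_0=\mathbb Z^r$ and $K_i/K_{i+1}$ lies in the free abelian group $A_{i+1}/K_{i+1}$. Hence $\mathbb CG$ has no zero divisors.

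The ring $\mathbb CG$ is a finite module over its central subring $(\mathbb CG_0)^G$. Inverting the nonzero elements of this subring therefore gives a division algebra $\mathcal D$. The action of $\mathbb CG$ on itself, viewed as a free right $\mathbb CG_0$-module, extends to an embedding
$$\mathcal D\subset M_e(\mathbb K),\qquad\mathbb K=\operatorname{Frac}\mathbb CG_0.$$
Specializing $\mathbb CG\to M_e(\mathbb CG_0)$ at a unitary character $\chi$ of $G_0$ gives the unitary representation $\sigma_\chi=\operatorname{Ind}_{G_0}^G\chi$.

Let $\varphi$ be a Laurent polynomial with purely imaginary values on $\mathbb T$. For $s\in\mathbb C$ define a representation of $A$ by
$$\rho_{\chi,s}(t_i)=\exp\big(s\,\varphi(\sigma_\chi(t_i))\big).$$
It is unitary for real $s$.

**Lemma 4.3** *Let $D_\Gamma$ be semipositive. There is an integer $\kappa$, depending on $j$ and $\varphi$, such that for almost every $\chi$ we have $\dim\ker D_{\rho_{\chi,s}}\ge e\kappa$ for all $s$, with equality outside a discrete set of $s$.*

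**Proof:** By Lemma 1.5 the twisted operator is conjugate to
$$D_\Gamma\otimes1+\sum_\alpha s^{|\alpha|}B_\alpha\otimes\sigma_\chi(y_\alpha),\qquad y_\alpha\in\mathbb CG.$$
Split the Sobolev space $W^{2m}$ and the space $L^2$ into $\ker D_\Gamma$ and its $L^2$-orthogonal complement. Let $h=\dim\ker D_\Gamma$. For small $s$ the block on the complement is invertible, so the kernel is isomorphic to that of the Schur complement. The Neumann series shows that the Schur complement is $\sigma_\chi(F(s))$, for a matrix
$$F\in M_h\big(\mathbb CG[[s]]\big)$$
independent of $\chi$.

Over the division ring $\mathcal D((s))$, row and column operations bring $F$ to the form $\operatorname{diag}(1,\dots,1,0,\dots,0)$. Let $\kappa$ be the number of zeros. As a matrix of size $he$ over the field $\mathbb K((s))$, the matrix $F$ then has nullity $e\kappa$.

The minors of this larger matrix are power series whose coefficients are Laurent polynomials in $\chi$. So for almost every $\chi$, the nullity of $\sigma_\chi(F(s))$ is $e\kappa$ for all small $s\ne0$. In an entire family of Fredholm operators, the dimension of the kernel is constant outside a discrete set and larger on that set. $\square$

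**Proof of the theorem:** We may assume $D_\Gamma$ semipositive. Apply Corollary 3.3 to $\rho_{\chi,s}$ for generic $\chi$ and generic real $s$. This gives $h^{(2)}(D_\Gamma)\le\kappa$.

For the opposite inequality take $s=1$ and let $\chi$ be uniformly distributed. The lemma gives
$$\kappa\le\mathbb E\,\mu_{\rho_{\chi,1}}(\{0\}).$$
The average of $\frac1e\operatorname{tr}\sigma_\chi$ is the canonical trace $\tau_G$, and each $t_i$ has infinite order in $G$. Replacing the letters of a word one at a time, we find for $\gamma\in A$ of word length $|\gamma|$ that
$$\Big|\mathbb E\,\tfrac1e\operatorname{tr}\rho_{\chi,1}(\gamma)-\tau_G(\gamma)\Big|\le|\gamma|\,\big\|e^{\varphi(z)}-z\big\|_{L^2(\mathbb T)}.$$
Now let $j\to\infty$, taking for $\varphi(e^{i\theta})$ the $j$-th Fourier partial sum of the function $i\theta$ on $(-\pi,\pi)$. Then the random representations $\rho_{\chi,1}$ are asymptotically regular. By Lemma 1.3, $\limsup_j\kappa\le h^{(2)}(D_\Gamma)$.

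So the integers $\kappa$ converge to $h^{(2)}(D_\Gamma)$, and they equal it for large $j$. For such $j$, a generic $\rho_{\chi,s}$ with real $s$ attains the minimum. $\square$

**Theorem 4.4** *If $\Gamma$ is virtually special, then every semipositive elliptic operator $D$ is of determinant class.*

**Proof:** Passing to a subgroup of finite index multiplies $\mu$ by the index. So we may assume $\Gamma\subset A$. Now combine Theorem 4.1 with Corollary 3.3. $\square$

**4.5** Let $D$ be a semipositive generalized Laplacian, and let $D'$ be its restriction to $(\ker D)^\perp$. For virtually special $\Gamma$, Theorem 4.4 shows that the second integral in
$$\log{\det}^{(2)}(D_\Gamma)=-\frac d{ds}\Big|_{s=0}\frac1{\Gamma(s)}\int_0^1t^{s-1}\operatorname{tr}_\Gamma e^{-tD'}dt-\int_1^\infty\operatorname{tr}_\Gamma e^{-tD'}\,\frac{dt}t\tag{5}$$
converges. So the $L^2$-determinant is always defined and positive. It agrees with that of [De] whenever the Gromov–Novikov–Shubin invariant is positive.

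**Corollary 4.6** *Let $\Gamma\subset A$ and let $D_\Gamma$ be selfadjoint.*

*i) A real number is an eigenvalue of $D$ on $L^2(X)$ if and only if it is an eigenvalue of every unitary twist $D_\rho$. In particular these eigenvalues form a discrete set, and their $\Gamma$-multiplicities are integers.*

*ii) If $x_0$ is not an eigenvalue of $D$, then $\mu([x-\varepsilon,x+\varepsilon])\le C/|\log\varepsilon|$ for all $x$ near $x_0$ and all $0<\varepsilon<1/2$.*

*The discreteness, and assertion ii), hold for all virtually special $\Gamma$.*

**Proof:** For i) apply Theorem 4.1 to $D_\Gamma-x$. For ii) use i) to choose $\rho$ with $D_\rho-x_0$ invertible. Theorem 3.2, applied to $(D_\rho-x)^2$, bounds $\int g((y-x)^2)\,d\mu(y)$ uniformly for $x$ near $x_0$. The integrand is at least $2|\log\varepsilon|$ for $|y-x|\le\varepsilon$. For the last assertion pass to a subgroup of finite index. $\square$

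The passage from a bound on a logarithmic integral to ii) is that of Craig and Simon [CS].

## 5 Convergence in towers

In this section $\Gamma$ is virtually special.

**Theorem 5.1** *Let $D_\Gamma$ be any elliptic operator. For every asymptotically regular sequence of finite dimensional unitary representations $\rho_j$,*
$$\frac{\dim\ker D_{\rho_j}}{\dim\rho_j}\longrightarrow h^{(2)}(D_\Gamma).$$
*In particular, $\dim\ker D_{\Gamma_j}/[\Gamma:\Gamma_j]\to h^{(2)}(D_\Gamma)$ for every normal tower.*

We give the applications first. Fix a normal tower. For selfadjoint $D$ write $\mu_j$ for the measure $\mu_\rho$ with $\rho=\mathbb C[\Gamma/\Gamma_j]$. The symbol $\det$ denotes the zeta-regularized product of the nonzero eigenvalues.

**Corollary 5.2** *If $D_\Gamma$ is selfadjoint, then $\mu_j(I)\to\mu(I)$ for every bounded interval $I$. Thus the normalized eigenvalue counting functions of a semipositive operator converge at every point.*

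**Corollary 5.3** *For every semipositive generalized Laplacian,*
$$\limsup_j\ \det(D_{\Gamma_j})^{1/[\Gamma:\Gamma_j]}\le{\det}^{(2)}(D_\Gamma).$$

**Corollary 5.4** *If $D_\Gamma$ is a selfadjoint operator of Dirac type, then $\eta(D_{\Gamma_j})/[\Gamma:\Gamma_j]$ converges to the $L^2$-eta invariant of $D_\Gamma$.*

For the signature operator, convergence of eta invariants is due to Lück and Schick [LS].

**Proof of Corollary 5.2:** By Lemma 1.3, $\limsup\mu_j(I)\le\mu(I)$ for compact $I$, and $\liminf\mu_j(I)\ge\mu(I)$ for open $I$. The masses of the endpoints converge, by the theorem applied to $D_\Gamma-x$. $\square$

**Proof of Corollaries 5.3 and 5.4:** We use a standard consequence of finite propagation speed ([CGT], see also [De, §3]). The normalized heat trace on $\Gamma_j\backslash X$ differs from the $\Gamma$-trace by $O(t^N)$ on $(0,1]$, for every $N$ and uniformly in $j$. The same holds for $De^{-tD^2}$ when $D$ is of Dirac type. For fixed $t$ these differences tend to zero, by Lemma 1.3.

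Compare (5) with the corresponding formula for $\log\det(D_{\Gamma_j})/[\Gamma: \Gamma_j]$. The first terms converge, by dominated convergence and Theorem 5.1. In the second terms the integrands converge pointwise, again by Theorem 5.1. Fatou's lemma now gives Corollary 5.3.

The eta invariant is the regularized value of
$$\pi^{-1/2}\int_0^\infty t^{-1/2}\operatorname{tr}(De^{-tD^2})\,dt,$$
and its $L^2$-version is formed with $\operatorname{tr}_\Gamma$. The normalized contributions of $(0,1]$ converge as before. The normalized contribution of $[1,\infty)$ is $\int\operatorname{sgn}(x)\operatorname{erfc}|x|\,d\mu_j(x)$. Its integrand is bounded, rapidly decreasing, and continuous except for a jump at $0$. So it converges by Lemma 1.3 and Corollary 5.2. $\square$

**Proof of the theorem:** We may assume $D_\Gamma$ semipositive. Let $\Gamma_0$ be a subgroup of finite index $e$ that lies in a right-angled Artin group, and put
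$$\rho_j'=\rho_j\otimes\mathbb C[\Gamma/\Gamma_0].$$
This sequence is asymptotically regular. Since $\rho_j'$ contains $\rho_j$, we have $\mu_{\rho_j}\le e\,\mu_{\rho_j'}$.

The operator $D_{\rho_j'}$ is the twist of $D_{\Gamma_0}$ by $\rho_j|_{\Gamma_0}$. So Corollary 3.3, applied to $\Gamma_0$, gives $\mu_{\rho_j'}(\{0\})\ge\mu(\{0\})$. By Lemma 1.3, $\limsup\mu_{\rho_j'}([0,\varepsilon])\le\mu([0,\varepsilon])$. Subtracting, we get
$$\limsup_j\mu_{\rho_j}((0,\varepsilon])\le e\,\mu((0,\varepsilon]).$$
On the other hand, Lemma 1.3 gives $\liminf\mu_{\rho_j}([0,\varepsilon])\ge\mu(\{0\})$. Letting $\varepsilon\to0$, we conclude that $\liminf\mu_{\rho_j}(\{0\})\ge\mu(\{0\})$. The opposite inequality is Kazhdan's. $\square$

**5.5 Examples:**

- On a closed hyperbolic 3-manifold the results apply to the universal covering, with an arbitrary metric, bundle and elliptic operator.
- Let $X_\Gamma$ be a compact complex manifold with a holomorphic vector bundle $F$. Then $\dim H^p(\Gamma_j\backslash X,F)/[\Gamma:\Gamma_j]$ converges to the $\Gamma$-dimension of the space of $L^2$-harmonic $F$-valued $(0,p)$-forms, and the holomorphic $L^2$-torsion of $F$ exists. No positivity or Kähler assumption is needed.

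**5.6 Remark:** The inequality in Corollary 5.3 can be strict, for the Diophantine reason familiar from [Lü2, Example 13.69]. Let $D=(-i\,d/dx+2\pi\theta)^2$ on $X=\mathbb R$, with $\Gamma=\mathbb Z$ and $\theta$ irrational. The $L^2$-determinant is $1$, and the determinant on $\mathbb R/N\mathbb Z$ is $4\sin^2(\pi N\theta)$. Take $N_1=2$, $N_{j+1}=2^{N_j^2}$ and $\theta=\sum1/N_j$. Along the tower $N_j\mathbb Z$ the normalized determinants tend to $0$. For the failure of the determinant approximation conjecture for group ring matrices, see [Ka].

**5.7 Question:** Theorem 4.4 is weaker than the hypothesis made in [De]. Is the Gromov–Novikov–Shubin invariant of every semipositive elliptic operator positive when $\Gamma$ is virtually special?

## References

[Ag1] I. Agol, Criteria for virtual fibering, *J. Topol.* 1 (2008).

[Ag2] I. Agol, The virtual Haken conjecture, *Doc. Math.* 18 (2013).

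[ACSY] O. Arizmendi, G. Cébron, R. Speicher, S. Yin, Universality of free random variables: atoms for non-commutative rational functions, *Adv. Math.* 443 (2024).

[At] M. F. Atiyah, Elliptic operators, discrete groups and von Neumann algebras, *Astérisque* 32–33 (1976).

[BGM] J. Banks, J. Garza-Vargas, S. Mukherjee, Point spectrum of periodic operators on universal covering trees, *Int. Math. Res. Not.* (2022).

[BHW] N. Bergeron, F. Haglund, D. T. Wise, Hyperplane sections in arithmetic hyperbolic manifolds, *J. London Math. Soc.* 83 (2011).

[BJ] J. Boschheidgen, A. Jaikin-Zapirain, Twisted $L^2$-Betti numbers for sofic groups, arXiv:2201.03268.

[Ch] R. Charney, An introduction to right-angled Artin groups, *Geom. Dedicata* 125 (2007).

[CGT] J. Cheeger, M. Gromov, M. Taylor, Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds, *J. Differential Geom.* 17 (1982).

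[CS] W. Craig, B. Simon, Subharmonicity of the Lyaponov index, *Duke Math. J.* 50 (1983).

[De] A. Deitmar, Regularized and $L^2$-determinants, *Proc. London Math. Soc.* 76 (1998).

[DW] D. DeGeorge, N. Wallach, Limit formulas for multiplicities in $L^2(\Gamma\backslash G)$, *Ann. of Math.* 107 (1978).

[ES] G. Elek, E. Szabó, Hyperlinearity, essentially free actions and $L^2$-invariants. The sofic property, *Math. Ann.* 332 (2005).

[Gr] E. R. Green, *Graph products of groups*, thesis, University of Leeds, 1990.

[HW1] F. Haglund, D. T. Wise, Special cube complexes, *Geom. Funct. Anal.* 17 (2008).

[HW2] F. Haglund, D. T. Wise, Coxeter groups are virtually special, *Adv. Math.* 224 (2010).

[IQS] G. Ivanyos, Y. Qiao, K. V. Subrahmanyam, Non-commutative Edmonds' problem and matrix semi-invariants, *Comput. Complexity* 26 (2017).

[J1] A. Jaikin-Zapirain, The base change in the Atiyah and the Lück approximation conjectures, *Geom. Funct. Anal.* 29 (2019).

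[J2] A. Jaikin-Zapirain, The universality of Hughes-free division rings, *Selecta Math.* 27 (2021).

[Ka] H. Kammeyer, A counterexample to the determinant approximation conjecture, arXiv:2609.15567.

[Ki] D. Kielak, Residually finite rationally solvable groups and virtual fibring, *J. Amer. Math. Soc.* 33 (2020).

[Ku] P. Kuchment, An overview of periodic elliptic operators, *Bull. Amer. Math. Soc.* 53 (2016).

[LOS] P. Linnell, B. Okun, T. Schick, The strong Atiyah conjecture for right-angled Artin and Coxeter groups, *Geom. Dedicata* 158 (2012).

[Lü1] W. Lück, Approximating $L^2$-invariants by their finite-dimensional analogues, *Geom. Funct. Anal.* 4 (1994).

[Lü2] W. Lück, *$L^2$-Invariants: Theory and Applications to Geometry and K-Theory*, Springer, 2002.

[LS] W. Lück, T. Schick, Approximating $L^2$-signatures by their compact analogues, *Forum Math.* 17 (2005).

[Ma] K. Mahler, On some inequalities for polynomials in several variables, *J. London Math. Soc.* 37 (1962).

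[NSV] F. Nazarov, M. Sodin, A. Volberg, Local dimension-free estimates for volumes of sublevel sets of analytic functions, *Israel J. Math.* 133 (2003).
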